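\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\sig}{\operatorname{sig}}

\title{A stretched-exponential lower bound for the Ramsey number\\ of the tetrahedron versus a star}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conlon, Fox, He, Mubayi, Suk and Verstra\"ete proved that
$2^{c\log^2 n}\le r(K_4^{(3)},S_n^{(3)})\le 2^{Cn^{2/3}\log n}$.
We raise the lower bound to $2^{c\sqrt{n/\log n}}$. The same bound follows for the grid Ramsey number of a rectangle versus a clique, which answers a question of those authors. The method also gives $G(r)\ge 2^{c\sqrt r}$ for the grid case of Shelah's cube lemma, where the best previous lower bound was quasipolynomial.
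\end{abstract}

\section{Introduction}

For $3$-uniform hypergraphs $H_1,H_2$, the Ramsey number $r(H_1,H_2)$ is the least $N$ such that every red/blue colouring of the triples of an $N$-set contains a red $H_1$ or a blue $H_2$. The star $S_n^{(3)}$ has a centre and $n$ leaves, and its edges are the $\binom n2$ triples containing the centre. Let $G_{a\times b}=K_a\square K_b$ be the grid graph. A \emph{rectangle} is the subgraph spanned by two rows and two columns. Let $\gr(G_{2\times2},K_n)$ be the least $N$ such that every red/blue edge-colouring of $G_{N\times N}$ contains a red rectangle or a blue $K_n$.

Conlon, Fox, He, Mubayi, Suk and Verstra\"ete \cite{CFHMSV} proved that
\begin{equation}\label{eq:old}
2^{c\log^2n}\ \le\ r(K_4^{(3)},S_n^{(3)})\ \le\ 2\gr(G_{2\times2},K_n)\ \le\ 2^{Cn^{2/3}\log n}
\end{equation}
for positive constants $c,C$. Their grid bounds are the ones quoted in the recent study \cite{HMPRS}, and we know of no later improvement for either function. They asked \cite[Problem 5.1]{CFHMSV} whether $\gr(G_{2\times2},K_n)\ge 2^{n^c}$ for some $c>0$. We show that the answer is yes, even for the hypergraph Ramsey number.

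\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$,
\[
r(K_4^{(3)},S_n^{(3)})\ge 2^{c\sqrt{n/\log n}}
\qquad\text{and}\qquad
\gr(G_{2\times2},K_n)\ge 2^{c\sqrt{n/\log n}}.
\]
\end{theorem}

Thus the logarithms of both functions lie between $n^{1/2-o(1)}$ and $n^{2/3+o(1)}$. We do not improve the upper bound. By monotonicity, Theorem~\ref{thm:main} also replaces the lower bounds $2^{c\log^2n}$ given in \cite{CFHMSV} for $r(K_5^{(3)}-e,S_n^{(3)})$ and for larger fixed grids versus $K_n$.

Our method also applies to an older problem. A rectangle in an edge-coloured grid is \emph{alternating} if each side has the same colour as the opposite side. Let $G(r)$ be the least $N$ such that every $r$-colouring of the edges of $G_{N\times N}$ has an alternating rectangle. The simplest case of Shelah's cube lemma \cite{Sh} gives $G(r)\le r^{\binom{r+1}2}+1$, and this has been improved only slightly (see \cite{Co,Mi}). Answering a question of Graham, Rothschild and Spencer, Conlon, Fox, Lee and Sudakov \cite{CFLS} proved that $G(r)$ is superpolynomial. Their bound $G(r)>2^{c(\log r)^{5/2}/\sqrt{\log\log r}}$ is the best earlier one that we know of.

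\begin{theorem}\label{thm:shelah}
If $m$ is a positive integer and $r\ge48(m+1)^2$, then $G(r)>2^m$. In particular, $G(r)\ge 2^{\Omega(\sqrt r)}$.
\end{theorem}

\paragraph{Method.}
We regard vertices as random strategies in a game on a binary tree. For two strategies, the positions that can be reached before they behave differently form a critical branching process. So, although the game tree is exponentially large, the position at which an opponent tells them apart has a short name. Section~\ref{sec:sig} shows that these names exclude alternating rectangles, and Section~\ref{sec:random} deduces Theorem~\ref{thm:shelah}. Section~\ref{sec:avg} shows that an average pair in any moderately large set needs far fewer names than our bound for the worst pair. Section~\ref{sec:hyp} constructs the hypergraph.

Sorting triples by binary level, and deleting the innermost triple of each tetrahedron, are ideas from \cite{CFHMSV}. Our use of random tags to lower the chromatic number of a conflict graph is in the spirit of \cite[Section 3]{CFLS}. We also use a martingale inequality of Rio \cite{Rio}, whose short proof we include.

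\section{Strategies and signatures}\label{sec:sig}

Fix positive integers $D$ and $q$. Let $W$ be the set of binary words of length less than $D$, including the empty word $\varnothing$. The children of a word $w$ are $w0$ and $w1$. A \emph{strategy} $x$ assigns to each $w\in W$ a \emph{bit} $x(w)\in\Z_2$ and a \emph{tag} $\hat x(w)\in[q]$. The \emph{play} of $x$ against $y$ is the sequence $w_0=\varnothing,w_1,\dots,w_D$, where $w_{j+1}$ is obtained by appending the bit $x(w_j)+y(w_j)$ to $w_j$. It is symmetric in $x$ and $y$.

Let $P=\{x,x'\}$ be a pair of strategies. Each $w\in W$ has one of three \emph{statuses} for $P$. It is
\begin{itemize}
\item \emph{split} if $x(w)\ne x'(w)$;
\item \emph{loose} if $x(w)=x'(w)$ and $\hat x(w)\ne\hat x'(w)$;
\item \emph{tight} if $x(w)=x'(w)$ and $\hat x(w)=\hat x'(w)$.
\end{itemize}
Let $T_P$ be the tree of all words of length at most $D$ that have no split proper prefix. A word of $T_P$ is a leaf if it is split or has length $D$. Otherwise both of its children are in $T_P$. For any strategy $y$, the plays of $x$ and of $x'$ against $y$ agree until they reach a leaf of $T_P$. Call this leaf $\ell(P,y)$.

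For every word $w$ of length at most $D$, define recursively
\begin{equation}\label{eq:width}
\kappa_P(w)=
\begin{cases}
1&\text{if $w$ has length $D$ or is split},\\
\max\{\kappa_P(w0),\kappa_P(w1)\}&\text{if $w$ is loose},\\
\kappa_P(w0)+\kappa_P(w1)&\text{if $w$ is tight}.
\end{cases}
\end{equation}
The \emph{width} of $P$ is $\kappa(P)=\kappa_P(\varnothing)$.

There is a labelling $\nu_P$ of the leaves of $T_P$ by $[\kappa(P)]$ such that
\begin{equation}\label{eq:label}
\text{two distinct leaves whose longest common prefix is tight have different labels.}
\end{equation}
Indeed, label the leaves below each $w\in T_P$ by $[\kappa_P(w)]$, working from the leaves to the root. At a loose word, keep the labels from both subtrees. At a tight word, add $\kappa_P(w0)$ to all labels below $w1$. Fix this labelling for each $P$.

If $\ell=\ell(P,y)$ has length less than $D$, define the \emph{signature}
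\[
\sig(P,y)=\big(\nu_P(\ell),\,y(\ell),\,\hat y(\ell)\big)\in[\kappa(P)]\times\Z_2\times[q].
\]
Otherwise the signature is undefined.

\begin{lemma}\label{lem:rect}
Let $P=\{x,x'\}$ and $Q=\{y,y'\}$ be pairs of strategies, and suppose that the four signatures below are defined. Then
\[
\sig(P,y)\ne\sig(P,y')\qquad\text{or}\qquad \sig(Q,x)\ne\sig(Q,x').
\]
\end{lemma}

\begin{proof}
Let $w$ be the first word in the play of $x$ against $y$ that is split for $P$ or for $Q$. It exists because $\ell(P,y)$ is split for $P$. All four plays between a member of $P$ and a member of $Q$ reach $w$, and $w\in T_P\cap T_Q$. By symmetry, assume that $w$ is split for $P$. Then $\ell(P,y)=\ell(P,y')=w$.

Suppose that $\sig(P,y)=\sig(P,y')$. Then $y$ and $y'$ have the same bit and the same tag at $w$. So $w$ is tight for $Q$, and in particular is not a leaf of $T_Q$. Since $x(w)\ne x'(w)$, the plays of $y$ against $x$ and against $x'$ continue to different children of $w$. Thus $\ell(Q,x)$ and $\ell(Q,x')$ are distinct leaves with longest common prefix $w$. By \eqref{eq:label} they have different labels, so $\sig(Q,x)\ne\sig(Q,x')$.
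\end{proof}

\section{Random strategies}\label{sec:random}

In a \emph{random strategy}, all bits and tags are independent and uniform. Let $x,x',y$ be independent random strategies, let $P=\{x,x'\}$, and put $\theta=1/q$. The signature $\sig(P,y)$ is undefined exactly when $x'$ has the same bits as $x$ on the first $D$ words of the play of $x$ against $y$. Hence
\begin{equation}\label{eq:undefined}
\Pr[\sig(P,y)\text{ is undefined}]=2^{-D}.
\end{equation}
The statuses of different words for $P$ are independent. Therefore $\kappa_P(w)$ has the distribution of $X_{D-|w|}$, where $X_0=1$ and, with $X_h'$ an independent copy of $X_h$,
\begin{equation}\label{eq:rec}
X_{h+1}\ \stackrel{d}{=}\
\begin{cases}
1&\text{with probability }1/2,\\
\max\{X_h,X_h'\}&\text{with probability }(1-\theta)/2,\\
X_h+X_h'&\text{with probability }\theta/2.
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:shelah}]
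Take $N=2^m$, $D=3m+1$ and $q=4D$. Put $a_h=\E\,2^{X_h-1}$. For $u,v\ge1$ we have $2^{\max\{u,v\}-1}\le2^{u-1}+2^{v-1}-1$, so \eqref{eq:rec} gives
\[
a_{h+1}\le\frac12+\frac12(2a_h-1)+\theta a_h^2=a_h+\frac{a_h^2}{4D}.
\]
Since $a_0=1$, induction gives $a_h\le1+h/D$ for $h\le D$. By Markov's inequality,
\[
\Pr[X_D>2m+2]\le 2^{-2m-1}.
\]

Give each of the $N$ columns and $N$ rows an independent random strategy. There are fewer than $N^2$ pairs consisting of two columns or of two rows. So the probability that one of them has width above $2m+2$ is less than $1/2$.

Colour the edge joining $(x,y)$ to $(x',y)$ by $\sig(\{x,x'\},y)$, and the edge joining $(x,y)$ to $(x,y')$ by $\sig(\{y,y'\},x)$. The grid has fewer than $N^3$ edges, so by \eqref{eq:undefined} the probability that some colour is undefined is less than $1/2$.

Some outcome therefore colours every edge, using at most $(2m+2)\cdot2q\le48(m+1)^2$ colours. By Lemma~\ref{lem:rect}, it has no alternating rectangle.
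\end{proof}

For Theorem~\ref{thm:main} we use far fewer tags. Logarithmically many suffice to keep the expected width bounded.

\begin{lemma}\label{lem:mean}
If $q\ge32\ln(2D+1)$, then $\E X_h\le2$ for all $0\le h\le D$.
\end{lemma}

\begin{proof}
Note that $\theta\le1/32$. Write $\mu_h=\E X_h\ge1$ and $M_h=\min\{X_h,X_h'\}\ge1$. Since $X_1\ge X_0$ and the recursion \eqref{eq:rec} is monotone, $X_{h+1}$ stochastically dominates $X_h$ for every $h\ge0$. So $\mu_h$ and $\E X_h^2$ are nondecreasing in $h$. Substituting $\max\{X_h,X_h'\}^2=X_h^2+(X_h')^2-M_h^2$ in \eqref{eq:rec}, we obtain
\[
0\le\E X_{h+1}^2-\E X_h^2=\theta\Big(\mu_h^2+\frac12\Big)-\frac{1-\theta}2\big(\E M_h^2-1\big).
\]
For $h\le D$ this gives
\begin{equation}\label{eq:two}
\E M_h^2-1\le4\theta\mu_h^2
\qquad\text{and}\qquad
\E X_h^2-1\le\tfrac32D\theta\mu_h^2.
\end{equation}
The first bound follows by rearranging, and the second by dropping the last term and summing over the indices below $h$.

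Fix $h\le D$ and put $p_t=\Pr[X_h>t]$. Then
\[
\mu_h-1=\sum_{t\ge1}p_t,\qquad
\E X_h^2-1=\sum_{t\ge1}(2t+1)p_t,\qquad
\E M_h^2-1=\sum_{t\ge1}(2t+1)p_t^2.
\]
By Cauchy--Schwarz and the first bound in \eqref{eq:two},
\[
\sum_{t=1}^Dp_t\le\Big(\sum_{t=1}^D\frac1{2t+1}\Big)^{1/2}(4\theta\mu_h^2)^{1/2}
\le\mu_h\sqrt{2\theta\ln(2D+1)}\le\frac{\mu_h}4.
\]
By the second bound, $\sum_{t>D}p_t\le(\E X_h^2-1)/(2D)\le\theta\mu_h^2$. Thus
\begin{equation}\label{eq:boot}
\mu_h\le1+\frac{\mu_h}4+\frac{\mu_h^2}{32}.
\end{equation}
We finish by induction, starting from $\mu_0=1$. If $\mu_{h-1}\le2$, then \eqref{eq:rec} gives $\mu_h\le\frac12+\mu_{h-1}\le\frac52$. Now \eqref{eq:boot} gives $\mu_h\le1+\frac58+\frac{25}{128}<2$.
\end{proof}

\section{The average width in every set}\label{sec:avg}

We first record a standard type of estimate for sums over pairs. All probability spaces here are finite.

\begin{lemma}\label{lem:ustat}
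Let $z_1,\dots,z_s$ be independent random variables and let $E$ be a set of pairs from $[s]$. For each $ab\in E$ with $a<b$, let $g_{ab}(z_a,z_b)$ be a function of absolute value at most $5$ whose conditional mean given either one of its arguments is zero. Put $\Delta=\sum_{ab\in E}g_{ab}(z_a,z_b)$. If $\lambda\ge0$ and $\lambda\sqrt{|E|}\le1/30$, then
\[
\E\exp(\lambda\Delta)\le\exp(400\lambda^2|E|).
\]
\end{lemma}

\begin{proof}
Rio's inequality \cite{Rio} states that martingale differences $d_1,\dots,d_k$ satisfy
\begin{equation}\label{eq:rio}
\Big\|\sum_j d_j\Big\|_p^2\le(p-1)\sum_j\|d_j\|_p^2\qquad(p\ge2).
\end{equation}
To prove it, it suffices to show that $\|X+Y\|_p^2\le\|X\|_p^2+(p-1)\|Y\|_p^2$ whenever $\E[Y\mid X]=0$. We may assume $\|X\|_p>0$. The function $A(u)=\E|X+uY|^p$ is convex with $A'(0)=0$, so it is positive everywhere. H\"older's inequality gives $A''\le p(p-1)A^{1-2/p}\|Y\|_p^2$. Hence $(A^{2/p})''\le\frac2pA^{2/p-1}A''\le2(p-1)\|Y\|_p^2$, and Taylor's theorem on $[0,1]$ gives the claim.

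Now let $d_b$ be the sum of $g_{ab}(z_a,z_b)$ over all $a<b$ with $ab\in E$. The $d_b$ are martingale differences when $z_1,z_2,\dots$ are exposed in order. For fixed $b$, the summands of $d_b$ are also martingale differences, if we expose $z_b$ first. Applying \eqref{eq:rio} twice gives $\|\Delta\|_p\le5(p-1)\sqrt{|E|}$.

Put $u=5\mathrm e\lambda\sqrt{|E|}\le1/2$. Since $\E\Delta=0$ and $p^p/p!\le\mathrm e^p$,
\[
\E\exp(\lambda\Delta)\le1+\sum_{p\ge2}u^p\le1+2u^2\le\exp(400\lambda^2|E|).\qedhere
\]
\end{proof}

From now on, fix an integer $m\ge2$ and put
\[
V=\{0,1\}^m,\qquad D=3m+1,\qquad q=\lceil32\ln(2D+1)\rceil.
\]
The \emph{level} of a triple of distinct vertices of $V$ is the first coordinate in which they do not all agree. The two vertices that agree in this coordinate form the \emph{base} of the triple, and the third vertex is its \emph{apex}.

We give each vertex $m$ strategies, one for each level $i\in[m]$. For a pair $P\subset V$ and a vertex $c\notin P$, let $T_{P,i}$, $\kappa_i(P)$ and $\sig_i(P,c)$ be the tree, width and signature computed from the level-$i$ strategies. Put
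\[
K(P)=\sum_{i=1}^m\kappa_i(P).
\]

\begin{proposition}\label{prop:avg}
The strategies can be chosen so that:
\begin{enumerate}
\item[(i)] for every triple, with level $i$, base $P$ and apex $c$, the signature $\sig_i(P,c)$ is defined;
\item[(ii)] every $S\subseteq V$ with $|S|\ge D$ satisfies $\sum_{P\in\binom S2}K(P)\le2000m\binom{|S|}2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose all strategies independently at random. By \eqref{eq:undefined}, (i) fails with probability at most $\binom{2^m}32^{-D}<1/12$. By averaging over subsets, it suffices to obtain (ii) for sets of size exactly $D$. Fix such a set $S$. All sums over $P$ below run over $\binom S2$. Define
\[
Y=\sum_PK(P),\qquad Z=\sum_P\sum_{i=1}^m|T_{P,i}\cap W|,\qquad F=Y+\frac ZD.
\]
A word of length $j$ belongs to $T_{P,i}$ with probability $2^{-j}$, so $\E|T_{P,i}\cap W|=D$. With Lemma~\ref{lem:mean}, this gives $\E F\le3m\binom D2$.

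Order the elements $(i,w)$ of $[m]\times W$ by nondecreasing length of $w$. At step $(i,w)$ expose, for every $a\in S$, the variable $z_a$ consisting of the bit and tag at $w$ of the level-$i$ strategy of $a$. Let $\Delta_{i,w}$ be the resulting change in the conditional expectation of $F$, and let
\[
E_{i,w}=\Big\{P\in\tbinom S2:\ w\in T_{P,i}\Big\}.
\]
The set $E_{i,w}$ is determined before this step, and $\sum_{i,w}|E_{i,w}|=Z$.

Condition on all earlier steps. We check that $\Delta_{i,w}$ has the form required by Lemma~\ref{lem:ustat}. The contribution of a pair $P=ab$ to $\Delta_{i,w}$ is the change in the conditional expectation of
\[
F_{P,i}=\kappa_i(P)+|T_{P,i}\cap W|/D.
\]
This variable depends only on the statuses of the words for $P$ at level $i$, which are independent. If $P\notin E_{i,w}$, the status of $w$ does not affect it, and the contribution is zero.

Suppose that $P\in E_{i,w}$, and consider changing the status of $w$ while keeping all other statuses fixed. By \eqref{eq:width}, $\kappa_P(w)$ changes by at most $\kappa_P(w0)+\kappa_P(w1)-1$, and the value at the root changes by no more than this. No proper descendant of $w$ has been exposed, so by Lemma~\ref{lem:mean} this bound has conditional mean at most $3$. Similarly, $|T_{P,i}\cap W|$ changes by at most the number of words of $W$ that can be reached from $w0$ or $w1$ without passing beyond a split word. This number has conditional mean $2(D-|w|-1)\le2D$. So the conditional expectations of $F_{P,i}$ given the three possible statuses of $w$ differ by at most $5$.

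The contribution $g_{ab}(z_a,z_b)$ of $P$ is therefore a mean-zero function of the status of $w$, of absolute value at most $5$. The distribution of this status is unchanged by conditioning on $z_a$ alone or on $z_b$ alone. Hence $g_{ab}$ has conditional mean zero given either argument.

Take $\lambda=1/(400D)$. Since $|E_{i,w}|\le D^2$, Lemma~\ref{lem:ustat} gives
\[
\E\big[\exp(\lambda\Delta_{i,w}-400\lambda^2|E_{i,w}|)\ \big|\ \text{earlier steps}\big]\le1.
\]
Iterating over all steps, we obtain $\E\exp(\lambda(F-\E F)-400\lambda^2Z)\le1$. Since $400\lambda^2=\lambda/D$, the terms involving $Z$ cancel, leaving
\[
\E\exp(\lambda Y)\le\exp(\lambda\E F)\le\exp\Big(3\lambda m\binom D2\Big).
\]
As $D\ge7$, Markov's inequality gives
\[
\Pr\Big[Y>2000m\binom D2\Big]\le\exp\Big(-\frac{1997\,m(D-1)}{800}\Big)\le\exp(-2mD).
\]
There are at most $2^{mD}$ choices of $S$, so (ii) fails with probability at most $\exp(-mD)<1/2$. Thus (i) and (ii) hold together with positive probability.
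\end{proof}

\section{The hypergraph}\label{sec:hyp}

Fix strategies as in Proposition~\ref{prop:avg}. We use two kinds of triples. Signatures will supply edges in a star whose centre is the apex. A small nonabelian group will supply edges in a star whose centre lies in the base.

Let $\Gamma$ be the dihedral group of order $10$. Fix four distinct reflections $\rho_{j,k}\in\Gamma$, indexed by $j,k\in\{0,1\}$. Reflections are involutions, a product of an odd number of them is not the identity, and a product of two distinct ones has order $5$. For each pair $P\subset V$, let
\[
\Sigma_P=\bigcup_{i=1}^m\ \{i\}\times\big([\kappa_i(P)]\times\Z_2\times[q]\big),
\qquad\text{so that}\qquad|\Sigma_P|=2qK(P).
\]
Independently for each pair $P$, choose uniformly at random its \emph{data}
\[
\big(\xi(P),\phi(P),\beta(P)\big)\in\Sigma_P\times\Gamma\times\{0,1\}.
\]
Each possible value has probability $1/(40qK(P))$.

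Consider a triple with level $i$, base $ab$ and apex $c$, and let $c_i$ be the $i$th coordinate of $c$. The triple is a \emph{candidate} if it is of one of the following two types.
\begin{description}
\item[Type 1:] $\phi(ac)=\phi(bc)=\phi(ab)$ and $\xi(ab)=(i,\sig_i(ab,c))$.
\item[Type 2:] $\phi(ac)=\rho_{c_i,\beta(ab)}\,\phi(bc)$.
\end{description}
Both conditions are symmetric in $a$ and $b$, and they are mutually exclusive.

A triple $abc$ of level $i$ is \emph{blocked} if there is a vertex $d$ that differs from $a,b,c$ in some coordinate before $i$ and for which $abd$, $acd$ and $bcd$ are all candidates. Let $H$ be the hypergraph on $V$ whose edges are the candidates that are not blocked.

\begin{lemma}\label{lem:free}
For every choice of the data, $H$ contains no $K_4^{(3)}$.
\end{lemma}

\begin{proof}
Suppose that four vertices span a $K_4^{(3)}$ in $H$, and let $i$ be the first coordinate in which they do not all agree. If three of them agree in this coordinate, their triple is blocked by the fourth vertex, a contradiction. So we may name them $a,b,c,d$ with $a_i=b_i=0$ and $c_i=d_i=1$. All four triples have level $i$. Two have base $ab$ and two have base $cd$.

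The reflections $\sigma=\rho_{1,\beta(ab)}$ and $\tau=\rho_{0,\beta(cd)}$ are distinct. Consider the cycle of values
\[
\phi(ac),\ \phi(bc),\ \phi(bd),\ \phi(ad),\ \phi(ac).
\]
Its four steps correspond to the triples $abc$, $bcd$, $abd$ and $acd$. Put $\varepsilon_j=0$ if the $j$th of these has type 1, and $\varepsilon_j=1$ otherwise. Going round the cycle gives
\[
\tau^{\varepsilon_4}\sigma^{\varepsilon_3}\tau^{\varepsilon_2}\sigma^{\varepsilon_1}=1.
\]
So an even number of the $\varepsilon_j$ equal $1$. Since none of $\sigma\tau$, $\tau\sigma$ and $(\tau\sigma)^2$ is the identity, either $\varepsilon_1=\varepsilon_3=0$ or $\varepsilon_2=\varepsilon_4=0$. In the first case, all values on the cycle equal $\phi(ab)$. In the second, they all equal $\phi(cd)$. In either case none of the four triples has type 2, so all have type 1. Comparing with $\xi(ab)$ and $\xi(cd)$, we get
\[
\sig_i(ab,c)=\sig_i(ab,d)\qquad\text{and}\qquad\sig_i(cd,a)=\sig_i(cd,b).
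\]
This contradicts Lemma~\ref{lem:rect}.
\end{proof}

Call a set $S\subseteq V\setminus\{v\}$ \emph{uniform at $v$} if $(\phi(va),\beta(va))$ is the same for all $a\in S$.

\begin{lemma}\label{lem:edge}
Fix the data of all pairs containing $v$, and suppose that $S$ is uniform at $v$. For each pair $ab\subseteq S$, there is a value of the data of $ab$ that forces $vab\in H$, whatever the data of the remaining pairs are.
\end{lemma}

\begin{proof}
Let $(\phi_0,\beta_0)$ be the common value of $(\phi(va),\beta(va))$ on $S$, and let $i$ be the level of $vab$. Take $\beta(ab)=1-\beta_0$, and choose the rest of the data as follows.
\begin{itemize}
\item If $v$ is the apex, take $\phi(ab)=\phi_0$ and $\xi(ab)=(i,\sig_i(ab,v))$. Then $vab$ has type 1.
\item Otherwise, by symmetry, assume that $b$ is the apex. Take $\phi(ab)=\rho_{b_i,\beta_0}\phi_0$, and let $\xi(ab)$ be any element of $\Sigma_{ab}$ with first coordinate $i$. Then $vab$ has type 2.
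\end{itemize}
In both cases $vab$ is a candidate and $\xi(ab)$ has first coordinate $i$.

Suppose that a vertex $d$ blocks $vab$. Then $vad$, $vbd$ and $abd$ are candidates with apex $d$ and a common level $j<i$. Put $\rho=\rho_{d_j,\beta_0}$ and $\rho'=\rho_{d_j,1-\beta_0}$. Since $vad$ and $vbd$ are candidates, both $\phi(ad)$ and $\phi(bd)$ lie in $\{\phi(vd),\rho\,\phi(vd)\}$. Hence
\[
\phi(ad)\phi(bd)^{-1}\in\{1,\rho\}.
\]
On the other hand, $abd$ cannot have type 1, because the first coordinate of $\xi(ab)$ is not $j$. So it has type 2, and $\phi(ad)\phi(bd)^{-1}=\rho'\notin\{1,\rho\}$. This contradiction shows that $vab$ is not blocked.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $s=160000\,qm^2+2$, so that $s\ge D$. For $v\in V$ and an $s$-set $S\subseteq V\setminus\{v\}$, call $(v,S)$ \emph{bad} if $S$ is uniform at $v$ and no triple $vab$ with $a,b\in S$ is an edge of $H$.

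Fix $(v,S)$ and condition on the data of the pairs containing $v$. If $S$ is not uniform at $v$, then $(v,S)$ is not bad. If it is uniform, then $(v,S)$ can be bad only if every $P\in\binom S2$ avoids the value supplied by Lemma~\ref{lem:edge}. The data of these pairs are independent. By convexity and Proposition~\ref{prop:avg}(ii),
\[
\sum_{P\in\binom S2}\frac1{K(P)}\ge\frac1{2000m}\binom s2.
\]
Consequently,
\[
\Pr[(v,S)\text{ is bad}]\le\prod_{P\in\binom S2}\Big(1-\frac1{40qK(P)}\Big)
\le\exp\Big(-\frac{s(s-1)}{160000\,qm}\Big)<\exp(-ms).
\]
There are at most $2^{m(s+1)}\le\exp(ms)$ choices of $(v,S)$. So we can fix the data so that none is bad.

Colour the edges of $H$ red and all other triples of $V$ blue. By Lemma~\ref{lem:free}, there is no red $K_4^{(3)}$. Suppose that there is a blue star with centre $v$ and $20s$ leaves. Since $(\phi(va),\beta(va))$ takes at most $20$ values, some $s$ of the leaves form a set $S$ that is uniform at $v$. Then $(v,S)$ is bad, a contradiction. Therefore
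\[
r(K_4^{(3)},S_{20s}^{(3)})>2^m.
\]
We have $20s\le Cm^2\log m$ for an absolute constant $C$. For large $n$, the choice $m=\lfloor\sqrt{n/(C\log n)}\rfloor$ gives $20s\le n$, which proves the first bound. The second follows from the middle inequality in \eqref{eq:old}, after decreasing $c$.
\end{proof}

\section{A remark on the remaining gap}

The two grid problems are directly related.

\begin{proposition}\label{prop:link}
If $3\le N<G(r)$ and $n\ge5r\ln N$, then $\gr(G_{2\times2},K_n)>N$.
\end{proposition}

\begin{proof}
Take an $r$-colouring of $G_{N\times N}$ with no alternating rectangle. Let each pair of columns and each pair of rows choose one of the $r$ colours independently and uniformly. Make an edge red if it has the colour chosen by the pair of columns or rows that it joins, and blue otherwise. A red rectangle would be alternating, so there is none. Within any one row or column, the edges are red independently with probability $1/r$. Since $n\ge6$, the expected number of blue copies of $K_n$ is at most $N^{n+2}\exp(-n(n-1)/(2r))<1$.
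\end{proof}

Hence an upper bound $\gr(G_{2\times2},K_n)\le2^{O(n^\alpha)}$ with $\alpha<1$ would imply $G(r)\le2^{O(r^{\alpha/(1-\alpha)})}$. In particular, lowering the exponent $2/3$ in the grid bound of \eqref{eq:old} would lower the exponent $2$ in Shelah's bound $G(r)\le2^{O(r^2\log r)}$. It remains open whether the true exponent in Theorem~\ref{thm:main} is $1/2$, $2/3$, or something in between.

\end{document}
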